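\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathcal{A}}
\newcommand{\Al}{\mathcal{A}_{\rm loc}}
\newcommand{\Ae}{\mathcal{A}^{e}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ind}{{\bf 1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{rem}[lem]{Remark}

\title{\bf Thermalization in uniform and staggered\\ self-dual kicked Ising chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The self-dual kicked Ising chain is a periodically driven system of quantum spins, and the basic example of a dual-unitary circuit. It is known to relax to infinite temperature from special ``solvable'' initial states, and is expected to do so from generic ones. We prove this when the longitudinal field $h$ is uniform and $h/\pi$ is irrational: every translation invariant product state, pure or mixed, converges to the infinite temperature state along a set of times of density one. Some assumption on the initial state is needed, since we also exhibit, for every $h$, a product of Bell pairs which has period two. Such exceptions disappear when the field has period $p\geq2$, its values and $\pi$ being rationally independent. The infinite temperature state is then the only stationary state, and all the Floquet eigenstates of large rings are thermal for spatially averaged observables. No disorder or noise is used. The proofs rely on the Kramers--Wannier duality which links the observables carried by two neighbouring light rays.\\
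{\bf Keywords:} kicked Ising chain, dual-unitary circuit, thermalization, eigenstate thermalization hypothesis, Kramers--Wannier duality, unique ergodicity.\\
{\bf AMS classification:} Primary 82C10, 46L55. Secondary 37A55, 81Q50.
\end{abstract}

\section{Introduction}

The kicked Ising chain \cite{Prosen} is one of the simplest models of many-body quantum chaos. It consists of spins $1/2$ indexed by $\Z$, with Pauli matrices $X_x,Y_x,Z_x$, evolving in discrete time. At the self-dual point \cite{AWGG}, one step of the evolution is given by
\begin{equation}\label{eq:U}
U=U_KU_I,\qquad U_K=\exp\Big(-\frac{i\pi}4\sum_xX_x\Big),\qquad
U_I=\exp\Big(-\frac{i\pi}4\sum_xZ_xZ_{x+1}-i\sum_xh_xZ_x\Big),
\end{equation}
where $h=(h_x)$ is the longitudinal field. The model is dual-unitary: it remains unitary when space and time are exchanged. Bertini, Kos and Prosen used this property to compute its disorder averaged spectral form factor \cite{BKP1} and its correlations at infinite temperature \cite{BKP3}.

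Out of equilibrium, the basic question is whether the chain \emph{thermalizes}, that is, whether the expectation of each local observable approaches its normalized trace. This is known for product states whose spins all lie on the equator of the Bloch sphere, or all at its poles \cite{BKP2}, and more generally for the solvable states of Piroli et al.\ \cite{PBCP}. These states relax in finite time even when $h=0$, where the model is free. For ergodic dual-unitary circuits, relaxation is expected from all states, see the review \cite{BCP}, but the usual diagrammatic computations then stop working. Foligno and Bertini \cite{FB} obtained maximal entanglement growth from generic states after adding noise in space and time. Vikram \cite{Vikram} treated most states of a given basis, which does not cover a prescribed state. The eigenstate thermalization hypothesis (ETH) was studied through correlation functions and numerics in \cite{FP}. Thermalization of large classes of states \cite{GUWZ,KR,Cat} and the strong ETH \cite{Tsuji} are known for some Clifford dynamics. These proofs use that Pauli strings are sent to Pauli strings, which fails for the fields considered here.

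Our approach is to classify the states that are invariant in both space and time, as one does for measures in rigidity theorems such as Rudolph's \cite{Rudolph}. We look at such a state along a light ray $x+t=u$. The observables attached to a ray form a new spin chain, and one passes from a ray to the next by a rotation followed by the Kramers--Wannier duality \cite{KW}. This operation erases information, unless a spin flip symmetry is broken. Symmetry breaking can come to an end only on a ray that has a continuous symmetry, and we show that continuous symmetries coexist badly with the duality.

In Section \ref{sec:rays}, we construct the chain carried by a ray and prove a mixing property at infinite temperature. Section \ref{sec:sym} studies the symmetries of two dual states. Its starting point is the incompatibility of order and disorder, proved for gapped ground states by Levin \cite{Levin}. The stationary states are treated in Section \ref{sec:stat}.

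Section \ref{sec:therm} contains the main results. In a uniform field with $h/\pi$ irrational, every translation invariant product state thermalizes along a set of times of density one (Theorem \ref{theo:uniform}). In a generic field of period $p\geq 2$, for instance a generic staggered field, the same holds for every $p$-periodic initial state, and the strong ETH is satisfied (Theorem \ref{theo:periodic}). Both conclusions of the latter theorem fail in a uniform field, because of an explicit periodic orbit (Proposition \ref{pro:scar}). Non-thermal eigenstates had previously been embedded in specially designed dual-unitary circuits by Logari\'c et al.\ \cite{LDPG}.

\section{The kicked Ising chain and its light rays}\label{sec:rays}

In this section we fix the notation, recall the ergodic decomposition of states, and rewrite the dynamics along light rays.

\subsection{The chain and its periodic states}

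Let $\A_I$ be the algebra of observables supported in a finite set $I\subset\Z$, let $\Al$ be the union of these algebras, and let $\A$ be its norm closure. A state is a positive linear form $m$ with $m(1)=1$. We write $m'\leq Cm$ when $Cm-m'$ is positive, and we denote composition by juxtaposition, so that $mR=m\circ R$. The infinite temperature state is the unique tracial state $\tr$ of $\A$, and $\|A\|_2^2=\tr(A^*A)$. The translation by one site to the right is $\tau$. Since $U_K$ and $U_I$ are products of commuting local unitaries, $\alpha(A)=U^*AU$ defines an automorphism of $\A$. Except in Proposition \ref{pro:scar}, we assume that, for some $p\geq1$,
\begin{equation}\tag{H}
h \text{ is $p$-periodic, and } \pi,h_1,\dots,h_p \text{ are linearly independent over }\mathbb Q.
\end{equation}

For a real sequence $a$ and a sequence of signs $\eps$, the \emph{rotation} $R_a$ and the \emph{reflection} $\eta_\eps$ are the automorphisms given by
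\[
R_a(Z_x)=Z_x,\quad R_a(X_x)=e^{2ia_xZ_x}X_x,\qquad \eta_\eps(Z_x)=\eps_xZ_x,\quad \eta_\eps(X_x)=X_x .
\]
They satisfy
\begin{equation}\label{eq:dihedral}
R_aR_b=R_{a+b},\qquad \eta_\eps R_a=R_{\eps a}\eta_\eps .
\end{equation}
Let $\T$ be the group of the $R_a$ with $a$ $p$-periodic. By (H) and Kronecker's theorem, for every integer $k\neq0$ the multiples of $kh$ are dense, modulo $\pi$, in the $p$-periodic sequences.

The global spin flip is $\eta=\eta_{-1}$. An observable is \emph{even} if $\eta A=A$ and \emph{odd} if $\eta A=-A$. The algebra $\Ae$ of even observables is generated by the $X_x$ and the $Z_xZ_{x+1}$, and $E=(1+\eta)/2$ projects onto it. A state $m$ is \emph{broken} if $m\eta\neq m$.

A state is \emph{$N$-ergodic} if it is extremal among the $\tau^N$-invariant states, and \emph{ergodic} if it is $N$-ergodic for some $N$. Since distant observables commute, the following classical result applies (see \cite[Sections 4.1 and 4.3]{BR}).

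\begin{theo}\label{theo:BR}
Let $N\geq1$. On $\A$, as well as on $\Ae$, each $\tau^N$-invariant state $m$ is the barycentre of a unique probability measure on the Borel set of $N$-ergodic states. Moreover, $m$ is $N$-ergodic if and only if, for all local self-adjoint $A$,
\[
\lim_{k\to\infty} m\bigg(\Big(\frac1k\sum_{j=1}^k\tau^{jN}A-m(A)\Big)^2\bigg)=0 .
\]
\end{theo}

We use three consequences.
\begin{itemize}
\item[(E1)] If $m'\leq Cm$ are both $\tau^N$-invariant, their measures satisfy $\lambda'\leq C\lambda$. This follows by decomposing $Cm-m'$ and using uniqueness.
\item[(E2)] An $N$-ergodic state of $\A$ restricts to an $N$-ergodic state of $\Ae$. If two $N$-ergodic states $m,m'$ agree on $\Ae$, then $m'\leq m'+m'\eta=m+m\eta$, so that $m'\in\{m,m\eta\}$.
\item[(E3)] If $m$ is $N$-ergodic and $k\geq1$, then $m=\frac1k\sum_{j<k}m'\tau^{jN}$ for some $kN$-ergodic state $m'$. Indeed, by extremality of $m$, this holds for almost every $m'$ in the decomposition of $m$ under $\tau^{kN}$. We call the states $m'\tau^{jN}$ \emph{components} of $m$.
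\end{itemize}

\subsection{The spin chain carried by a light ray}

Let $Z(x,t)=\alpha^t(Z_x)$. From \eqref{eq:U} we get $Z(x,-1)=-Y_x$ and $Z(x,1)=-Z_{x-1}Z_{x+1}e^{2ih_xZ_x}Y_x$. Hence
\begin{equation}\label{eq:motion}
Z(x,t+1)=Z(x-1,t)\,Z(x+1,t)\,e^{2ih_xZ(x,t)}\,Z(x,t-1).
\end{equation}
The \emph{ray} $u\in\Z$ is the family $z^u_x=Z(x,u-x)$, $x\in\Z$. Note that $\alpha(z^u_x)=z^{u+1}_x$, and that \eqref{eq:motion} reads
\begin{equation}\label{eq:rays}
z^{u+1}_xz^{u+1}_{x+1}=e^{2ih_xz^u_x}\,z^{u-1}_{x-1}z^{u-1}_x .
\end{equation}

\begin{lem}\label{lem:edge}
$(i)$ If $x\leq u$, then $z^u_x=Z_uW$ with $W$ supported in $(-\infty,u)$.\\
$(ii)$ The elements of a ray commute. Moreover $z^u_y$ and $z^{u-1}_x$ anticommute if $y\leq x$, and commute if $y>x$.
\end{lem}

\begin{proof}
$(i)$ follows by induction on $t=u-x\geq0$: on the right of \eqref{eq:motion}, all the factors but $Z(x+1,t)$ are supported in $(-\infty,x+t]$.

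For $(ii)$, applying a power of $\alpha$ allows us to choose $u$. If $y\leq x$, take $u=x$. Then $z^u_y=Z_xW$ commutes with $z^u_x=Z_x$ and anticommutes with $z^{u-1}_x=-Y_x$. If $y>x$, take $u=y$. Then $z^u_y=Z_y$, while $z^{u-1}_x$ is supported in $(-\infty,y)$.
\end{proof}

By $(ii)$, the formulas
\[
\iota_u(Z_x)=z^u_x,\qquad \iota_u(X_x)=z^{u-1}_{x-1}z^{u-1}_x
\]
respect the Pauli relations. They define an embedding $\iota_u$ of $\A$ into itself, which preserves $\tr$ by uniqueness of the trace. By \eqref{eq:rays},
\begin{equation}\label{eq:step}
\iota_{u+1}=\iota_uR_hK\quad\text{on }\Ae,\qquad\text{where}\quad K(X_x)=Z_{x-1}Z_x,\quad K(Z_xZ_{x+1})=X_x .
\end{equation}
Here $K$ is the Kramers--Wannier automorphism of $\Ae$. It preserves $\tr$, commutes with $\tau$, and satisfies $K^2=\tau^{-1}$. It also exchanges reflections and half-turns. Namely, for integer sequences $a$ and $b$, one checks on the generators of $\Ae$ that
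\begin{align}
KR_{\pi a/2}&=\eta_\eps K&&\text{if }\ \eps_{x-1}\eps_x=(-1)^{a_x}\text{ for all }x,\label{eq:Ka}\\
R_{\pi b/2}K&=K\eta_\eps&&\text{if }\ \eps_x\eps_{x+1}=(-1)^{b_x}\text{ for all }x.\label{eq:Kb}
\end{align}

For $u\leq w$, the \emph{strip} $\St_{u,w}$ is the algebra generated by $\iota_u(\Al)$ and the rays $u+1,\dots,w$. It contains $\iota_j(\Al)$ for $u\leq j\leq w$. Every local observable belongs to a strip, because $Z_x=z^x_x$ and $Y_x=-z^{x-1}_x$. Let also $\St_{-\infty,w}$ be the algebra generated by all the rays $j\leq w$.

\begin{lem}\label{lem:strip}
Let $z=z^{w+1}_0$. Then $\St_{u,w+1}=\St_{u,w}+z\St_{u,w}$, and $\tr$ vanishes on $z\St_{-\infty,w}$.
\end{lem}

\begin{proof}
By \eqref{eq:rays}, each $z^{w+1}_x$ belongs to $z\,\iota_w(\Al)$. For the first claim it is thus enough to see that $z\St_{u,w}z\subset\St_{u,w}$. The algebra $\iota_j(\Al)$ and one element of the ray $j-1$ generate this whole ray, and then $\iota_{j-1}(\Al)$ by \eqref{eq:rays}. So $\St_{u,w}$ is generated by $\iota_w(\Al)$ and one element of each ray $u,\dots,w-1$. We choose these elements of the form $Z(x,w+1)$, so that they commute with $z=Z(0,w+1)$. As for $\iota_w(\Al)$, it is generated by the $z^w_x$ and the $z^{w+1}_xz^{w+1}_{x+1}$, each of which commutes or anticommutes with $z$.

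For the second claim, let $B\in\St_{-\infty,w}$. Applying a power of $\alpha$, we may assume that $z$ and $B$ only involve operators $Z(x,t)$ with $t\geq0$. By Lemma \ref{lem:edge}$(i)$, $zB$ is then the product of $Z_{w+1}$ and of an operator supported in $(-\infty,w]$.
\end{proof}

\subsection{Mixing at infinite temperature}

Consider the two maps of $\A$ into itself
\[
\Phi=R_hKE,\qquad \Psi=R_{-h}K^{-1}E .
\]
They are multi-site versions of the light-cone channels of \cite{BKP3}. They preserve $\tr$ and the identity, and they increase neither $\|\cdot\|$ nor $\|\cdot\|_2$.

\begin{pro}\label{pro:contract}
For all $A\in\Al$, both $\Phi^kA$ and $\Psi^kA$ converge in norm to $\tr(A)$.
\end{pro}

\begin{proof}
The symmetry $x\mapsto-x$ exchanges $K$ and $K^{-1}$, and the field $(-h_{-x})$ satisfies (H). So it suffices to treat $\Phi$.

By \eqref{eq:step}, $\Phi(\A_{[r,s]})$ is contained in the algebra generated by $Z_{r-1}$, $\A_{[r,s-1]}$ and $Z_s$. The even part of this algebra is generated by the $X_x$, $r\leq x<s$, and the $Z_{x-1}Z_x$, $r\leq x\leq s$. Hence $\Phi^2(\A_{[r,s]})\subset\A_{[r-1,s-1]}$. Therefore $\tau^p\Phi^{2p}$ acts on the finite dimensional space of traceless elements of $\A_{[r,s]}$. Since $\tau^p$ commutes with $\Phi$, we only have to exclude an eigenvector $A$ with an eigenvalue of modulus one.

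For such an $A$, the norm $\|\Phi^kA\|_2$ does not depend on $k$. As $E$ is an orthogonal projection, all the $\Phi^kA$ are even. Let $B=KA$. Both $B$ and $R_hB$ are even, so that $R_{-h}B=\eta R_hB=R_hB$ by \eqref{eq:dihedral}. Thus $B$ is fixed by $R_{2h}$, hence by $\T$, and $\Phi A=B$. The same argument applied to $\Phi A$ shows that $KB$ is fixed by $\T$.

Suppose now that $B$ and $KB$ are fixed by all the $M$-periodic rotations, and choose signs with $\eps_{x+M}=-\eps_x$. By \eqref{eq:Ka} and \eqref{eq:Kb}, $\eta_\eps$ fixes $KB$ and $B$. By \eqref{eq:dihedral}, these two operators are then fixed by $R_{\eps a}$ for each $M$-periodic $a$, and so by all the $2M$-periodic rotations. Iterating from $M=p$, we find that the local operators $B$ and $KB$ are fixed by all rotations. They are therefore polynomials in the $Z_x$. But $K$ sends an even polynomial in the $Z_x$ to a polynomial in the $X_x$. So $KB$, and then $A$, is a scalar, which is a contradiction.
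\end{proof}

Let $\gamma=\tau^p\alpha^{-p}$. This is the translation along the rays: $\gamma(z^u_x)=z^u_{x+p}$.

\begin{pro}\label{pro:mixing}
For all $A,B\in\Al$, $\tr(A^*\gamma^jB)\to\tr(A^*)\tr(B)$ as $j\to+\infty$.
\end{pro}

\begin{proof}
Let $P_u$ be the orthogonal projection of $L^2(\A,\tr)$ onto the closure of $\St_{-\infty,u}$. By Lemma \ref{lem:strip}, $P_w$ sends $\St_{u,w+1}$ into $\St_{u,w}$. Since $A$ belongs to a strip, we get $P_uA=\iota_u(A')$ for some $u$ and some local $A'$, with $\tr(A')=\tr(A)$. The same lemma and \eqref{eq:step} give
\[
P_{u-1}\iota_u(A')=\iota_u(EA')=\iota_{u-1}(\Phi A').
\]
Hence $P_{u-k}A=\iota_{u-k}(\Phi^kA')$, which tends to $\tr(A)$ by Proposition \ref{pro:contract}.

The field $(h_{-x})$ also satisfies (H). By symmetry, $P'_vA\to\tr(A)$ as $v\to-\infty$, where $P'_v$ is the projection associated with the algebra generated by the $Z(x,t)$ with $t-x\leq v$. It remains to notice that $\gamma^jB$ is in the range of $P'_{v-2pj}$, for some $v$ depending only on $B$.
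\end{proof}

\section{Order, disorder and continuous symmetries}\label{sec:sym}

This section only deals with the chain carried by a ray. Its main result is Proposition \ref{pro:axes}, which limits the number of rotated copies of a broken state whose duals can be invariant under $\T$.

\subsection{The dual of a broken state}

The \emph{dual} of a state $n$ is the state $n^*=nKE$.

\begin{lem}\label{lem:disorder}
Let $n$ be $N$-ergodic and broken.\\
$(i)$ The dual $n^*$ is $N$-ergodic, and it is the only $N$-ergodic state equal to $nK$ on $\Ae$.\\
$(ii)$ There is no site $x$ such that $n^*$ is invariant under all the rotations supported by $\{x\}$.
\end{lem}

\begin{proof}
Let $m$ be $N$-ergodic and equal to $nK$ on $\Ae$. Choose an odd Pauli string $P$ with $n(P)\neq0$. If $\bar P$ is an average of translates $\tau^{jN}P$, then $n(\bar P^2)\geq n(P)^2$. So $n(P\,\tau^{jN}P)$ does not tend to $0$, that is
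\begin{equation}\label{eq:string}
\limsup_{j\to\infty}|m(W_j)|>0,\qquad\text{where } W_j=K^{-1}(P\,\tau^{jN}P).
\end{equation}
Now $PZ_0$ is even and $K^{-1}(Z_0Z_{jN})=X_1\cdots X_{jN}$. Hence, up to a phase, $W_j$ is a Pauli string whose factors are all equal to $X$ on $[r,jN-r]$, where $r$ does not depend on $j$.

Let $Q$ be an odd Pauli string and $c=m(Q)$. Let $\bar Q$ be the average of $k$ consecutive translates of $Q$ by multiples of $N$, all supported in $[r,\infty)$. For large $j$, $\bar Q$ anticommutes with $W_j$, so that
\[
2|c|\,|m(W_j)|=\big|m\big(W_j(\bar Q-c)+(\bar Q-c)W_j\big)\big|\leq2\,m\big((\bar Q-c)^2\big)^{1/2}.
\]
We let $j\to\infty$ and then $k\to\infty$. By \eqref{eq:string} and Theorem \ref{theo:BR}, $c=0$. Thus $m=mE=n^*$. Since $nK$ is $N$-ergodic on $\Ae$, this applies to almost every state in the decomposition of $n^*$, which proves $(i)$.

If $(ii)$ failed for $x$, it would fail for each site of $x+N\Z$. For large $j$, a rotation at one of these sites changes $W_j$ into $-W_j$. This contradicts \eqref{eq:string}.
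\end{proof}

\subsection{Rotations preserving a state and its dual}

For a state $m$, let $\Lambda(m)$ be the vector space of periodic real sequences $a$ such that $mR_{\theta a}=m$ for all real $\theta$. It does not change when $m$ is composed with a rotation or with $\eta$.

\begin{lem}\label{lem:inherit}
Let $m$ be a finite convex combination of ergodic states, and let $m'\leq Cm$ be a state invariant under some $\tau^N$. Then $\Lambda(m)\subset\Lambda(m')$.
\end{lem}

\begin{proof}
Let $a\in\Lambda(m)$. By (E3), after replacing $N$ by a multiple, $a$ is $N$-periodic and $m$ decomposes into finitely many $N$-ergodic states. The maps $R_{\theta a}$ permute these states, and by continuity in $\theta$ they fix each of them. By (E1), $m'$ is a combination of the same states.
\end{proof}

\begin{lem}\label{lem:double}
Let $n$ be $N$-ergodic and broken.\\
$(i)$ Let $a\in\Lambda(n^*)$ be integer valued and $\eps_{x-1}\eps_x=(-1)^{a_x}$. Then $\eps\Lambda(n)\subset\Lambda(n)$. If moreover $\eps$ is $N$-periodic, then $n$ is invariant under $\eta_\eps$ or under $\eta_{-\eps}$.\\
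$(ii)$ Let $b\in\Lambda(n)$ be integer valued and $\eps_x\eps_{x+1}=(-1)^{b_x}$. Then $\eps\Lambda(n^*)\subset\Lambda(n^*)$.
\end{lem}

\begin{proof}
In both cases $\eps$ is periodic. In case $(i)$, \eqref{eq:Ka} shows that $n\eta_\eps$ and $n$ agree on $\Ae$. The last claim of $(i)$ then follows from (E2). We also get $n\eta_\eps\leq n+n\eta$, and Lemma \ref{lem:inherit} yields $\Lambda(n)\subset\Lambda(n\eta_\eps)$. By \eqref{eq:dihedral}, this means that $\eps\Lambda(n)\subset\Lambda(n)$. In case $(ii)$, \eqref{eq:Kb} shows that $n^*\eta_\eps$ and $n^*$ agree on $\Ae$. Both vanish on odd observables, so they are equal, and we conclude by \eqref{eq:dihedral}.
\end{proof}

Two periodic subsets $V,W$ of $\Z$ \emph{interlace} if they can be enumerated as $(v_k)_{k\in\Z}$ and $(w_k)_{k\in\Z}$ with $v_k\leq w_k<v_{k+1}$ for all $k$.

\begin{lem}\label{lem:interlace}
Let $n$ be ergodic and broken. There are no interlacing sets $V,W$ with $\ind_V\in\Lambda(n^*)$ and $\ind_W\in\Lambda(n)$.
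\end{lem}

\begin{proof}
Suppose that such sets exist. The sequence $\eps$ associated with $a=\ind_V$ in Lemma \ref{lem:double}$(i)$ alternates along $W$. Hence $\Lambda(n)$ contains $\frac12(1\pm\eps)\ind_W$, and one of these is the indicator of $\{w_{2k},k\in\Z\}$. In the same way, by Lemma \ref{lem:double}$(ii)$ with $b=\ind_W$, the space $\Lambda(n^*)$ contains the indicator of $\{v_{2k},k\in\Z\}$. These two new sets interlace again. By induction, $\Lambda(n^*)$ contains the indicator of $\{v_{2^jk},k\in\Z\}$ for every $j$. Letting $j\to\infty$ and testing on local observables, we find that $n^*$ is invariant under the rotations supported by $\{v_0\}$. This contradicts Lemma \ref{lem:disorder}$(ii)$.
\end{proof}

\subsection{Reflecting axes}

Let $n$ be $N$-ergodic, with $N$ a multiple of $p$. For $j\in\Z$, set $n_j=nR_{jh}$. We say that the \emph{axis} $j$ of $n$ is broken if $n_j$ is broken, and that it is \emph{reflecting} if in addition $(n_j)^*$ is $\T$-invariant.

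\begin{pro}\label{pro:axes}
Let $n$ be $p$-ergodic.\\
$(i)$ If $p\geq2$, then $n$ has at most one reflecting axis.\\
$(ii)$ If $p=1$, then $n$ has at most two reflecting axes.\\
$(iii)$ If $n$ is the dual of a broken $p$-ergodic state, then $n$ has no reflecting axis.
\end{pro}

The proof occupies the rest of the section.

\subsubsection*{Step 1: Three observations}

\begin{itemize}
\item[(A1)] Suppose that $n_j$ and $n_k$, $j\neq k$, are invariant under the same periodic reflection $\eta_\eps$. By \eqref{eq:dihedral}, $n_j$ is invariant under the rotation of angles $2(k-j)h\,\ind_{\eps=-1}$. By Kronecker's theorem, $a\ind_{\eps=-1}\in\Lambda(n)$ for every $p$-periodic $a$. In particular, if two axes are unbroken, then $n$ is $\T$-invariant and all its axes are unbroken.
\item[(A2)] We have $(n\eta)_j=n_{-j}\eta$, and a state has the same dual as its image by $\eta$. So if the axis $k$ is unbroken, then $n_{2k-j}=n_j\eta$, and the axis $j$ is reflecting if and only if the axis $2k-j$ is.
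\item[(A3)] A reflecting axis of $n$ is reflecting for each component $n'$ of $n$. Indeed, $n_j$ is an average of translates of $n'_j$, so $n'_j$ is broken. Moreover $(n'_j)^*\leq C(n_j)^*$, so Lemma \ref{lem:inherit} applies.
\end{itemize}

\subsubsection*{Step 2: The case $p\geq2$}

Suppose that $j\neq k$ are reflecting. By (A3), we may replace $n$ by a $2p$-ergodic component. Let $G$ be the multiplicative group of sign sequences such that $\eps_{x-1}\eps_x$ is $p$-periodic. It has $2^{p+1}$ elements. Half of them are $p$-periodic, and the others satisfy $\eps_{x+p}=-\eps_x$. By Lemma \ref{lem:double}$(i)$, the $\eps\in G$ such that $n_j\eta_\eps=n_j$ form a subgroup of index at most $2$, and the same holds for $n_k$. The intersection of these two subgroups has index at most $4$. So it contains some $\eps\neq1$, which can be chosen $p$-periodic if $p\geq3$. We apply (A1) to this $\eps$.

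If $\eps$ is $p$-periodic, pick $r$ with $\eps_r=-1$ and let $V=W=r+p\Z$. Otherwise $p=2$ and $\{\eps=-1\}=\{r,r+1\}+4\Z$ for some $r$; we take this set for $W$, and $V=r+1+2\Z$. In both cases $V$ and $W$ interlace, $\ind_V\in\Lambda((n_j)^*)$ and $\ind_W\in\Lambda(n_j)$. This contradicts Lemma \ref{lem:interlace} and proves $(i)$. Since the axis $0$ of a dual is unbroken, $(iii)$ follows from $(i)$ and (A2) when $p\geq2$.

\subsubsection*{Step 3: The case $p=1$}

Suppose that $(ii)$ or $(iii)$ fails. In the first case, let $J$ be a set of three reflecting axes. In the second case, let $J=\{j,-j\}$ where $j$ is reflecting. By (A2) and (A3), the elements of $J$ are reflecting for every component $n'$ of $n$. We claim that, for periodic $\eps$,
\begin{equation}\label{eq:claim}
\begin{array}{c}
\text{if each $n'_j$, $j\in J$, is invariant under $\eta_\eps$ or $\eta_{-\eps}$,}\\
\text{then $\Lambda(n')$ contains $\ind_{\eps=-1}$ or $\ind_{\eps=1}$.}
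\end{array}
\end{equation}
By (A1), it suffices that two axes of $J$ make the same choice of sign. This is clear when $J$ has three elements. In the second case, write $n=m^*$. By Lemma \ref{lem:disorder}$(i)$, the components of $n$ are the duals of the components of $m$, so they are unbroken. Hence $n'_{-j}=n'_j\eta$, and these two states are invariant under the same reflections.

Let $n^{(0)}=n$, and let $n^{(k+1)}$ be a $2^{k+1}$-ergodic component of $n^{(k)}$. By Lemma \ref{lem:inherit}, $\Lambda(n^{(k)})$ increases with $k$. We show by induction on $k$ that there exists $r=r_k$ such that
\begin{equation}\label{eq:induction}
\ind_{C_i}\in\Lambda(n^{(k)})\quad\text{for }0\leq i<k,\qquad\text{where } C_i=r+2^i+2^{i+1}\Z .
\end{equation}
Note that $C_0,\dots,C_{k-1}$ partition the complement of $r+2^k\Z$. There is nothing to prove for $k=0$. Assume \eqref{eq:induction}, and let $n'=n^{(k+1)}$ and $j\in J$. Lemma \ref{lem:double}$(ii)$ with $b=\ind_{C_i}$ shows that $\Lambda((n'_j)^*)$ is stable under multiplication by the indicator of
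\[
(r-2^i,\,r+2^i]+2^{i+2}\Z .
\]
This space contains the constants. So it contains the product of these indicators over $i<k$, which is the indicator $a$ of $\{r,r+1\}+2^{k+1}\Z$. In Lemma \ref{lem:double}$(i)$, this $a$ corresponds to the sequence $\eps$ equal to $-1$ exactly on $r+2^{k+1}\Z$. By \eqref{eq:claim}, $\Lambda(n')$ contains the indicator of $r+2^{k+1}\Z$ or that of its complement. In the former case we replace $r$ by $r+2^k$, which leaves $C_0,\dots,C_{k-1}$ unchanged. In the latter case we keep $r$ and subtract $\sum_{i<k}\ind_{C_i}$. Either way $\ind_{C_k}\in\Lambda(n')$, and the induction is complete.

Thus $n^{(k)}$ is invariant under the rotation by a constant angle $\theta$ of all the sites outside $r_k+2^k\Z$. Since $n$ is the average of the $2^k$ translates of $n^{(k)}$, we get for $A\in\A_I$
\[
|n(R_\theta A)-n(A)|\leq 2\|A\|\,|I|\,2^{-k}.
\]
Letting $k\to\infty$ gives $\ind_\Z\in\Lambda(n)$. For $j\in J$, this contradicts Lemma \ref{lem:interlace} applied to $n_j$ with $V=W=\Z$. \hfill$\Box$

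\section{Stationary states}\label{sec:stat}

A state $\omega$ of $\A$ is \emph{stationary} if it is invariant under $\alpha$ and $\tau^p$. Its \emph{ray state} $m=\omega\iota_u$ does not depend on $u$. It is $\tau^p$-invariant because $\iota_u\tau^p=\gamma\iota_u$, and by \eqref{eq:step},
\begin{equation}\label{eq:fixed}
m=mR_hK\quad\text{on }\Ae .
\end{equation}

\begin{theo}\label{theo:stat}
Assume {\rm(H)}, and let $\omega$ be a stationary state. If $p=1$, assume in addition that its ray state satisfies $m\eta\leq Cm$ for some $C<\infty$. Then $\omega=\tr$.
\end{theo}

We proceed in four steps.

\subsubsection*{Step 1: A Markov chain of ergodic states}

Let $\lambda$ be the measure on $p$-ergodic states with barycentre $m$. For a $p$-ergodic state $n$, let $f(n)$ and $g(n)$ be the states $n$ and $nR_hK$ of $\Ae$. They are $p$-ergodic by (E2). By \eqref{eq:fixed} and Theorem \ref{theo:BR}, $f$ and $g$ have the same law under $\lambda$. So the kernel
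\[
n\longmapsto\lambda\big(\,\cdot\mid f=g(n)\big)
\]
preserves $\lambda$. Let $(m_k)_{k\in\Z}$ be the corresponding stationary Markov chain. Almost surely (a.s.), for all $k$,
\begin{equation}\label{eq:chain}
m_{k+1}=m_kR_hK\quad\text{on }\Ae .
\end{equation}
By (E2), this determines $m_{k+1}$ up to $\eta$. When $p=1$, (E1) shows that the image of $\lambda$ by $\eta$ is at most $C\lambda$. Since $f(n\eta)=f(n)$, the same inequality holds for the conditional laws. Hence, given the past, each possible value of $m_{k+1}$ has probability at least $1/(1+C)$.

\subsubsection*{Step 2: Absence of turning times}

Call the time $k$ \emph{ordered} if $m_kR_h$ is broken, and \emph{turning} if $k-1$ is ordered and $k$ is not. We show that a.s.\ there is no turning time.

If $k-1$ is ordered, then $m_k=(m_{k-1}R_h)^*$ by Lemma \ref{lem:disorder}, so $m_k$ is unbroken. If moreover $k$ is turning, then the axes $0$ and $1$ of $m_k$ are unbroken, and $m_k$ is $\T$-invariant by (A1). This has two consequences. First, the axis $1$ of $m_{k-1}$ is reflecting. Second, by \eqref{eq:chain} and $K^2=\tau^{-1}$,
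\begin{equation}\label{eq:turn}
m_{k+1}\in\{n,n\eta\}\qquad\text{with } n=m_{k-1}R_h\tau^{-1},
\end{equation}
so that the axis $0$ of $m_{k+1}$ is reflecting.

Suppose that the event $D=\{1\text{ is turning}\}$ has positive probability. By Poincar\'e recurrence, a.s.\ on $D$ there are arbitrarily large turning times. If two consecutive times were ordered, there would be a turning time $k$ such that $k-2$ is ordered. Then $m_{k-1}$ would be the dual of a broken state and would have a reflecting axis, against Proposition \ref{pro:axes}$(iii)$. Therefore, a.s.\ on $D$,
\begin{equation}\label{eq:next}
\text{if $k$ is ordered, then $k+1$ is turning and the axis $1$ of $m_k$ is reflecting.}
\end{equation}

Let $p\geq2$. On $D$, the axis $0$ of $m_2$ is reflecting. If its axis $1$ is broken, this axis is reflecting by \eqref{eq:next}. If not, the axis $2$ is reflecting by (A2). Both cases contradict Proposition \ref{pro:axes}$(i)$.

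Let $p=1$. By (A1), the broken state $n$ in \eqref{eq:turn} has at most one unbroken axis. By (A2), for at least one of $n$ and $n\eta$, the axes $1$ and $2$ are both broken. So, by Step 1, with positive probability $D$ holds and the axes $1$ and $2$ of $m_2$ are broken. On this event, by \eqref{eq:next}, the time $3$ is turning and the axis $1$ of $m_2$ is reflecting. By \eqref{eq:turn} and Step 1 again, with positive probability we also have $m_4=m_2R_h\tau^{-1}$. Since $\tau$ now commutes with $R_h$, the axis $1$ of $m_4$ is the axis $2$ of $m_2$ up to a translation. It is broken, hence reflecting by \eqref{eq:next}. So $m_2$ has the three reflecting axes $0,1,2$, against Proposition \ref{pro:axes}$(ii)$.

\subsubsection*{Step 3: The ray state is the trace}

By Step 2, the indicator of the ordered times is a.s.\ non-decreasing. Being stationary, it is a.s.\ constant. If all times are ordered, then $m_{k+1}=(m_kR_h)^*=m_k\Phi$, so $m_0=m_{-k}\Phi^k$ for all $k\geq0$. If no time is ordered, then \eqref{eq:chain} gives $m_kR_h=m_{k+1}K^{-1}E=m_{k+1}R_h\Psi$, so $m_0R_h=m_kR_h\Psi^k$ for all $k\geq0$. In both cases Proposition \ref{pro:contract} yields $m_0=\tr$. Hence $m=\tr$.

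\subsubsection*{Step 4: From one ray to the whole chain}

We have shown that $\omega=\tr$ on $\St_{u,u}$. Assume that this holds on $\St_{u,w}$. By Lemma \ref{lem:strip}, it extends to $\St_{u,w+1}$ provided that $\omega(A)=0$ for each $A\in z^{w+1}_0\St_{u,w}$. All the $\gamma^jA$ belong to this same space, so the products $(\gamma^iA)^*\gamma^jA$ belong to $\St_{u,w}$. As $\omega\gamma=\omega$, the Cauchy--Schwarz inequality gives
\[
|\omega(A)|^2=\Big|\omega\Big(\frac1k\sum_{j=1}^k\gamma^jA\Big)\Big|^2\leq\frac1{k^2}\sum_{i,j=1}^k\tr\big((\gamma^iA)^*\gamma^jA\big).
\]
By Proposition \ref{pro:mixing}, the right side tends to $|\tr(A)|^2=0$. Thus $\omega=\tr$ on every strip, and so on $\A$. \hfill$\Box$

\section{Uniform and periodic fields}\label{sec:therm}

We say that a state $\omega$ \emph{thermalizes} if, for every local observable $A$,
\begin{equation}\label{eq:therm}
\lim_{T\to\infty}\frac1T\sum_{t=1}^T\big|\omega(\alpha^tA)-\tr(A)\big|=0 .
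\end{equation}
Equivalently, along a set of times of density one, the reduced density matrix of every finite block converges to the maximally mixed one.

\begin{lem}\label{lem:cesaro}
If $\omega$ is $\tau^p$-invariant and $\frac1T\sum_{t=1}^T\omega\alpha^t\to\tr$ weakly, then $\omega$ thermalizes.
\end{lem}

\begin{proof}
Any limit of the empirical measures of $(\omega\alpha^t)_{t\leq T}$ is carried by the compact set of $\tau^p$-invariant states, and has barycentre $\tr$. Since $\tr$ is $p$-ergodic, this limit is the Dirac mass at $\tr$.
\end{proof}

\subsection{Thermalization in a uniform field}

A translation invariant state $\omega$ has \emph{finite energy} if there exists $C<\infty$ such that
\begin{equation}\label{eq:FE}
\omega(X_0AX_0)\leq C\,\omega(A)
\end{equation}
for every positive local $A$ in the algebra generated by $Z_0$ and the spins at negative sites. As in percolation theory, the term means that both values of $Z_0$ keep a probability bounded away from zero, whatever has been observed on the left.

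\begin{theo}\label{theo:uniform}
Let $h_x=h$ for all $x$, with $h/\pi$ irrational. Every translation invariant state with finite energy thermalizes. Moreover every translation invariant product state, pure or mixed, thermalizes.
\end{theo}

\begin{proof}
Let $\omega$ have finite energy, and let $\bar\omega$ be a limit point of $\frac1T\sum_{t\leq T}\omega\alpha^t$. This state is stationary, and its ray state $m$ is the corresponding limit of $\frac1T\sum_{t\leq T}\omega\iota_t$. Let $A\in\A_{[-k,k]}$ be positive and $t>k$. By Lemma \ref{lem:edge}$(i)$, $\iota_t(A)$ belongs to the algebra generated by $Z_t$ and the spins to the left of $t$, and
\[
X_t\,\iota_t(A)\,X_t=\iota_t(\eta A).
\]
So \eqref{eq:FE} gives $\omega\iota_t(\eta A)\leq C\omega\iota_t(A)$, and in the limit $m\eta\leq Cm$. By Theorem \ref{theo:stat}, $\bar\omega=\tr$, and Lemma \ref{lem:cesaro} applies.

Now let $\omega$ be a product state, and $\mu=|\omega(Z_0)|$. If $\mu<1$, then \eqref{eq:FE} holds with $C=(1+\mu)/(1-\mu)$. If $\mu=1$, then $U_I$ leaves $\omega$ unchanged, and $\omega\alpha$ is a product state with $\mu=0$.
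\end{proof}

\subsection{Eigenstate thermalization in a periodic field}

For $L$ a multiple of $p$, let $U_L$ be the unitary \eqref{eq:U} on the ring $\Z/L\Z$. For a local $A$ and large $L$, let $\bar A_L=\frac pL\sum_{j=1}^{L/p}\tau^{pj}A$, seen as an operator on this ring.

\begin{theo}\label{theo:periodic}
Assume {\rm(H)} with $p\geq2$. Then every $\tau^p$-invariant state thermalizes. Moreover, for every local $A$,
\[
\lim_{L\to\infty}\ \max_\psi\ \big|\langle\psi,\bar A_L\psi\rangle-\tr(A)\big|=0,
\]
where the maximum is over all the unit eigenvectors $\psi$ of $U_L$.
\end{theo}

For eigenvectors of definite momentum, $\bar A_L$ can of course be replaced by $A$.

\begin{proof}
The limit points of the time averages of a $\tau^p$-invariant state are stationary. So the first claim follows from Theorem \ref{theo:stat} and Lemma \ref{lem:cesaro}. For the second one, choose a unit eigenvector $\psi_L$ of each $U_L$. Any limit point of the functionals $A\mapsto\langle\psi_L,\bar A_L\psi_L\rangle$ is a $\tau^p$-invariant state. It is also $\alpha$-invariant, since $\alpha(A)=U_L^*AU_L$ for large $L$. By Theorem \ref{theo:stat}, it is the trace.
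\end{proof}

\subsection{A periodic orbit in a uniform field}

We finally show that the assumptions made for $p=1$ cannot be dropped. Write $X^\theta=\cos\theta\,X+\sin\theta\,Y$, and let $G(\theta,\theta')$ be the maximally entangled state of two spins defined by
\[
X^\theta\otimes Z=1,\qquad Z\otimes X^{\theta'}=1 .
\]

\begin{pro}\label{pro:scar}
Let $h_x=h$ be any constant. The product $\omega$ of the states $G(\frac\pi2-2h,\frac\pi2)$ over the pairs $(2k,2k+1)$ satisfies $\omega\alpha^2=\omega$. Consequently, with $A=Y_0Z_1$, there is a stationary state which gives to $A$ the value $\frac12\cos^2h$. For every even $L\geq4$, $U_L$ has a unit eigenvector $\psi$ with $\langle\psi,\bar A_L\psi\rangle\geq\frac12\cos^2h$.
\end{pro}

\begin{proof}
We follow the operators which define the state. First,
\[
U_IX_x^\theta U_I^*=Z_{x-1}X_x^{\theta+2h+\pi}Z_{x+1}.
\]
So $U_I$ turns $\omega$ into the product of the states $G(\theta,-\frac\pi2)$, with $\theta=2h-\frac\pi2$, over the pairs $(2k+1,2k+2)$. Next, $B\mapsto U_KBU_K^*$ sends $(X,Y,Z)$ to $(X,Z,-Y)$. The two relations defining $G(\theta,-\frac\pi2)$ become
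\[
-(\cos\theta\,X+\sin\theta\,Z)\otimes Y=1,\qquad Y\otimes Z=1 .
\]
On the subspace where $Y\otimes Z=1$, we have $X\otimes Y=-Z\otimes X$, and the first relation reads $Z\otimes X^{-\theta}=1$. Hence $\omega\alpha$ is the product of the states $G(\frac\pi2,\frac\pi2-2h)$ over the pairs $(2k+1,2k+2)$. This is the image of $\omega$ by $x\mapsto-x$. This symmetry commutes with $\alpha$, so $\omega\alpha^2=\omega$.

The average of $\omega$, $\omega\tau$, $\omega\alpha$ and $\omega\alpha\tau$ is stationary, and gives to $A$ the value $\frac14(1+0+0+\cos2h)=\frac12\cos^2h$. The same computation holds on an even ring. There the averaged density matrix commutes with $U_L$, so it is a mixture of eigenvectors, and one of them satisfies the claimed inequality.
\end{proof}

\begin{rem}[Scope of the results]
The orbit of Proposition \ref{pro:scar} shows that an ergodic dual-unitary circuit, even one that mixes along light rays as in Proposition \ref{pro:mixing}, need not thermalize from all states. It violates finite energy, since in each pair the value of $Z$ at the right site can be read on the left site.

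Our proofs use ergodic decompositions and compactness, and give no rate of convergence. They do not decide whether the exceptional times allowed by \eqref{eq:therm} really occur. Rational values of $h/\pi$, and parameters away from the self-dual point, are not covered.
\end{rem}

\end{document}
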